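\documentclass{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\gs}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fx}{\mathfrak X}
\newcommand{\ok}{\mathcal O_K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bM}{\overline M}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\ainf}{A_{\mathrm{inf}}}
\newcommand{\rg}{\mathrm R\Gamma}
\newcommand{\mv}{\rightsquigarrow}

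\begin{document}

\title{Torsion log prismatic $F$-crystals and semi-stable lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F30, 11S20}

\begin{abstract}
Let $\fx$ be a proper semi-stable formal scheme over the ring of integers of a $p$-adic field $K$. We prove that $H^i_\et(\fx_C,\bZ/p^n)$ is a quotient of two lattices in a semi-stable representation with Hodge--Tate weights in $[0,i]$, with no condition on $p$, $i$, $n$ or the ramification of $K$. This answers a question left open by Emerton--Gee and recorded by \v Coupek. It follows from a classification in all weights: the torsion semi-stable representations with weights in $[0,r]$ are exactly the \'etale realizations of torsion log prismatic $F$-crystals of height at most $r$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main theorems on torsion semi-stable representations}
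This paper is about lifting torsion objects of $p$-adic Hodge theory to characteristic zero without enlarging the range of weights. The statements need a few notations.

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$. Let $C=\widehat{\overline K}$, $G_K=\mathrm{Gal}(\overline K/K)$ and $W=W(k)$. Fix a uniformizer $\pi$ and a system $\pi^\flat$ of $p$-power roots of $\pi$. The cyclotomic character has Hodge--Tate weight $-1$.
\begin{itemize}
\item Let $\gs=W[[u]]$, with Frobenius $\varphi(u)=u^p$. Let $E\in W[u]$ be the minimal polynomial of $\pi$, rescaled by a unit of $W$ so that $E(0)=p$.
\item The triple $(\gs,(E),u^{\mathbb N})$ is the Breuil--Kisin log prism. It covers the final object of the absolute log prismatic topos of $\ok$. Let $\gs^\bullet$ be its \v Cech nerve.
\item We map $\gs$ to $\ainf=W(\mathcal O_C^\flat)$ by $u\mapsto[\pi^\flat]$.
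\end{itemize}

\begin{defn}[Galois objects]
A \emph{semi-stable lattice with weights in $[0,r]$} is a $G_K$-stable $\bZ_p$-lattice in a semi-stable representation with Hodge--Tate weights in $[0,r]$. A finite $\bZ_p[G_K]$-module is \emph{torsion semi-stable with weights in $[0,r]$} if it is a quotient of such a lattice.
\end{defn}

\begin{defn}[Prismatic objects]\label{def:intro}
\leavevmode
\begin{enumerate}
\item A \emph{crystal} is a finitely generated $\gs$-module with a descent datum with respect to $\gs^\bullet$. Morphisms of crystals are called \emph{horizontal} maps.
\item An \emph{$F$-crystal of height $\le r$} is a crystal $M$ with an injective horizontal map $\varphi_M:\varphi^*M\to M$ whose cokernel is killed by $E^r$. It is \emph{free} if $M$ is free over $\gs$. It is \emph{torsion} if $M$ is killed by a power of $p$ and has no $u$-torsion.
\item The descent datum gives a $G_K$-action on $M\otimes_\gs\ainf$. The \emph{\'etale realization} of $M$ is
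\[T(M)=(M\otimes_\gs W(C^\flat))^{\varphi=1}.\]
\end{enumerate}
\end{defn}

By a theorem of Du--Liu (Theorem \ref{thm:DL}), free $F$-crystals classify semi-stable lattices. Our first theorem is the torsion counterpart.

\begin{theorem}\label{thm:main}
Let $r\ge1$.
\begin{enumerate}
\item Every torsion $F$-crystal $M$ of height $\le r$ fits into an exact sequence
\[0\to P'\to P\to M\to0\]
of $F$-crystals, where $P$ and $P'$ are free of height $\le r$. The rank of $P$ can be bounded in terms of $r$ and the length of $T(M)$ alone, independently of $p$ and $K$.
\item A finite $\bZ_p[G_K]$-module is torsion semi-stable with weights in $[0,r]$ if and only if it is isomorphic to $T(M)$ for a torsion $F$-crystal $M$ of height $\le r$.
\end{enumerate}
\end{theorem}

Log prismatic cohomology produces torsion $F$-crystals which come with no lift to characteristic zero. Theorem \ref{thm:main} supplies one, and this gives our second theorem.

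\begin{theorem}\label{thm:geo}
Let $\fx$ be a proper semi-stable $p$-adic formal scheme over $\ok$, with geometric generic fiber $\fx_C$. Let $i,n\ge1$.
\begin{enumerate}
\item $H^i_\et(\fx_C,\bZ/p^n)$ is torsion semi-stable with weights in $[0,i]$.
\item $H^i_\et(\fx_C,\bZ/p^n)$ embeds $G_K$-equivariantly into $L/p^nL$ for a semi-stable lattice $L$ with weights in $[0,i]$.
\item $H^i_\et(\fx_C,\bZ_p)$ is a quotient of a semi-stable lattice with weights in $[0,i]$.
\end{enumerate}
\end{theorem}

\begin{remark}[Known cases]
Theorem \ref{thm:geo} is immediate from the rational comparison theorem when the $\bZ_p$-cohomology is torsion-free in degrees $i$ and $i+1$. Beyond that, the closest results that we know are the following.
\begin{enumerate}
\item For schemes with good reduction over an absolutely unramified $K$, and for $i<p-1$, part (1) follows from the theories of Fontaine--Laffaille \cite{FL} and Fontaine--Messing \cite{FM}, even with crystalline lattices.
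\item Emerton--Gee \cite[\S1.3, \S1.4]{EG} consider projective varieties with strictly semi-stable reduction, and $n=1$. They prove part (2) for $i=1$. For $i>1$ they obtain the analogous statement for each \emph{irreducible subquotient} of $H^i$. Their method uses hypersurface sections and the weak Lefschetz theorem.
\item \v Coupek \cite[\S1]{Cou} records the general case of part (1) as open. He points out that it is the obstacle to applying the results of Caruso--Liu \cite{CL} on torsion semi-stable representations to \'etale cohomology.
\item The prototype of Theorem \ref{thm:main} is Raynaud's theorem that a finite flat commutative $p$-group scheme over $\ok$ embeds into a $p$-divisible group \cite[Thm.~3.1.1]{BBM}. If one forgets the descent datum, resolving a torsion Breuil--Kisin module by free ones is elementary, cf.\ \cite[\S2.3]{Kis}. But this only sees the Galois group of $K(\pi^{1/p^\infty})$.
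\end{enumerate}
\end{remark}

\begin{remark}[What is new]
Theorem \ref{thm:geo} removes the semisimplification from \cite{EG}. It also allows any $n$, and it needs neither projectivity nor algebraicity. Theorem \ref{thm:main} has no restriction on $p$, $r$ or $K$. It implies that a torsion semi-stable representation with weights in $[0,r]$ is already a quotient of such a lattice whose rank is bounded by a function of $r$ and its length. We do not claim that $M$ lifts to an $F$-crystal of the same rank, and the lattices we construct need not be crystalline when $\fx$ is smooth.
\end{remark}

\begin{construction}[Roadmap for Theorem \ref{thm:main}]
An $F$-crystal is a fixed point of the operation ``pull back by Frobenius, then modify along $E$''. We find the fixed point modulo $u$ first, and then lift it.
\begin{enumerate}
\item The Frobenius pull-back of a crystal carries an operator $\theta$, which plays the role of $u\frac{d}{du}$. Suppose a basis $z_i$ of $\varphi^*P$ with weights $t_i$ is Griffiths transversal for $\theta$. Then the elements $E^{-t_i}z_i$ span a crystal, as with the divided Frobenii of \cite{FL}.
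\item Transversality is a system of differential equations, and in general these are obstructed. We use only two kinds of equations:
\[\theta z=z'\quad(\text{strings}),\qquad\qquad \theta z=E^hz'+uw\quad(\text{jumps}).\]
Neither is obstructed, because the first can be solved for $z'$ and the second for $w$.
\item Modulo $u$, a crystal is a module with a monodromy operator. Each generator of $M$ of weight $r$ uses up one Jordan block of size $r$, whose monodromy afterwards becomes more and more divisible by $p$. Strings alone would therefore lead to a cover of infinite rank. A jump removes one factor of $p$ from the monodromy. With jumps the used blocks can be restored, and the process closes up in finite rank. This is the main point of the paper.
\item Frobenius pull-back turns a congruence modulo $u^b$ into one modulo $u^{pb}$, while solving for $w$ loses one power of $u$. So the iteration converges $u$-adically. This step is a form of Dwork's trick.
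\end{enumerate}
\end{construction}

\subsection{Structure of the paper}
\begin{enumerate}
\item Part One: crystals. \S\ref{sec:rings} describes the ring $\gs^1$, and \S\ref{sec:crystals} introduces the operators $\nabla$ and $\theta$. In \S\ref{sec:modif} we solve the transversality equations and modify crystals along $E$.
\item Part Two: the fixed point. It is constructed modulo $u$ in \S\ref{sec:logpoint}. It is lifted in \S\ref{sec:lift}, where Theorem \ref{thm:main} is proved.
\item Part Three: geometry. Theorem \ref{thm:geo} is proved in \S\ref{sec:geo}.
\end{enumerate}

\section{Notations and log prismatic rings}\label{sec:rings}

This section records what we use about the \v Cech nerve $\gs^\bullet$, and the theorem of Du--Liu. We write $\fm=(p,u)$, and $x^{[n]}=x^n/n!$.

\begin{notation}
Put $A=\gs^1$. By \cite[\S5]{DL} (see also \cite[\S6.1]{GMW}),
\[A=\gs[y]\{y/E\}^\wedge_\delta,\qquad\delta(1+y)=0.\]
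The two face maps $\gs\to A$ send $u$ to $u$ and to $v:=u(1+y)$. We regard $A$ as a $\gs$-algebra through the first one, and we put $X=y/E$.

The ring $A$ is $\fm$-adically complete, both face maps are flat, and the formation of this prismatic envelope commutes with the base change $\gs\to\gs/u=W$ \cite[Prop.~3.13]{BS}. We have $\gs^2=A\widehat\otimes_{v,\gs,u}A$. The middle face map $\Delta:A\to\gs^2$ sends $1+y$ to $(1+y)\otimes(1+y)$. The degeneracy map $\sigma:A\to\gs$ sends $X$ to $0$.
\end{notation}

\begin{lemma}\label{lem:ring}
\leavevmode
\begin{enumerate}
\item $A/uA$ is the $p$-completed divided power algebra over $W$ on $X$. In this ring,
\[\varphi(X)=\frac{(1+pX)^p-1}{p}\in pX+pX^2W[X].\]
\item Modulo $\fm$ we have $\Delta(X^{[n]})=\sum_{i+j=n}X^{[i]}\otimes X^{[j]}$.
\item The subring $\gs+EA$ contains $v$ and $\varphi(A)$.
\item $E(v)=\omega E(u)$ for a unit $\omega\in1+uA$.
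\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $A/uA=W[y]\{y/p\}^\wedge_\delta$ is $p$-torsion free, and the formula for $\varphi(X)$ comes from $\varphi(1+y)=(1+y)^p$. So $X^p=\varphi(X)-p\delta(X)$ is divisible by $p$, and $X$ has all divided powers by \cite[Lem.~2.35]{BS}. This gives a map $D\to A/uA$ from the completed divided power algebra $D$.

The same formula defines an endomorphism $\varphi$ of $D$. It lifts Frobenius, since $\varphi(X^{[n]})$ and $(X^{[n]})^p$ both lie in $pD$ for $n\ge1$. Thus $D\to A/uA$ is a map of $\delta$-rings, and the universal property of the envelope gives a map back. Both composites are $\delta$-maps fixing $X$, so both are the identity.

(2) Modulo $u$ we have $\Delta(X)=X\otimes1+1\otimes X+pX\otimes X$. Moreover $(pX\otimes X)^{[i]}=p^iX^i\otimes X^{[i]}$ is divisible by $p$ for $i\ge1$.

(3) We have $v=u+uEX$. For $i\ge1$,
\[\varphi^i(E)\varphi^i(X)=(1+y)^{p^i}-1\in EA.\]
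The ring $A/E$ is flat over $\ok$, and $\varphi^i(E)$ is nonzero in $\ok$. Hence $\varphi^i(X)\in EA$. Now $\varphi(\delta^m(X))$ is a polynomial in $\varphi(X),\dots,\varphi^{m+1}(X)$ with rational coefficients and no constant term. It therefore vanishes in the $p$-torsion free ring $A/E$. The $\delta^m(X)$ topologically generate $A$ over $\gs$, and $\gs+EA=\{b: b-\sigma(b)\in EA\}$ is closed. The claim follows.

(4) The difference $E(v)-E(u)$ is a multiple of $v-u=uEX$.
\end{proof}

\begin{notation}
Choose lifts $b_n\in A$ of the $X^{[n]}\in A/uA$, with $b_0=1$ and $\sigma(b_n)=0$ for $n\ge1$. By flatness and completeness, $A$ is the $\fm$-adically completed direct sum of the $\gs b_n$. Let $d_n:A\to\gs$ be the coordinate functions. For $t\in\bZ$ put
\[\nabla=d_1,\qquad\nabla_t(b)=\nabla(\omega^tb).\]
By Lemma \ref{lem:ring}(4), $\nabla_t-\nabla$ takes values in $u\gs$.
\end{notation}

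\begin{theorem}[Du--Liu {\cite[\S5]{DL}}]\label{thm:DL}
The functor $T$ is an equivalence from free $F$-crystals of height $\le r$ to semi-stable lattices with weights in $[0,r]$.
\end{theorem}

We have stated the theorem in its covariant form. Recall also that $T$ is exact, because $C^\flat$ is algebraically closed. A torsion $F$-crystal $M$ is, as a module, a successive extension of free $k[[u]]$-modules. Hence $E$ is a nonzerodivisor on $M$, and $T(M)$ has the same length as the $W$-module $M/uM$.

\section{Log prismatic crystals: the operators $\nabla$ and $\theta$}\label{sec:crystals}

The goal here is to control a crystal by a single operator. The main statement is Lemma \ref{lem:criterion}, which lets us test stability and horizontality on generators.

\subsection{Analysis of descent data}
A descent datum on a finitely generated $\gs$-module $N$ is the same as an additive map $\rho:N\to N\otimes_\gs A$ such that
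\[\rho(gx)=\rho(x)g(v)\ \ (g\in\gs),\qquad(1\otimes\sigma)\rho=\mathrm{id},\qquad(\rho\otimes1)\rho=(1\otimes\Delta)\rho.\]
The linearization of $\rho$ is then automatically bijective, as the \v Cech nerve is a groupoid.

A $\gs$-linear map $d:A\to\gs$ acts on $N$ by $dx=(1\otimes d)\rho(x)$. The module $N\otimes_\gs A$ is the completed direct sum of the $N\otimes b_n$, and
\[\rho(x)=\sum_{n\ge0}d_nx\otimes b_n,\qquad d_nx\to0.\]
So a submodule is a subcrystal if and only if it is stable under all $d_n$. A linear map is horizontal if and only if it commutes with all $d_n$. For example, $u^aN$, $EN$ and $\fm N$ are subcrystals.

\begin{lemma}\label{lem:criterion}
Let $N$ and $N_1$ be crystals. Let $x_i\in N$, and let $t_i$ be integers.
\begin{enumerate}
\item Let $N'$ be the submodule generated by the $x_i$. If $\nabla_{t_i}x_i\in N'$ for all $i$, then $N'$ is a subcrystal.
\item Suppose that the $x_i$ generate $N$. A linear map $f:N\to N_1$ with $f(\nabla_{t_i}x_i)=\nabla_{t_i}f(x_i)$ for all $i$ is horizontal.
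\end{enumerate}
\end{lemma}

\begin{proof}
Let $N''$ be the intersection of all subcrystals containing $N'$. On the crystal $N''/\fm N''$ the operators $d_n$ are $k$-linear, and $\nabla_t=\nabla$. By Lemma \ref{lem:ring}(2) we also have $d_n=\nabla^n$ there. The image of $N'$ in $N''/\fm N''$ is stable under $\nabla$, so it is a subcrystal. Its preimage $N'+\fm N''$ is then a subcrystal containing $N'$, hence equals $N''$. Nakayama's lemma gives (1). For (2), apply (1) to the graph of $f$.
\end{proof}

\begin{construction}[Crystals modulo $u$]\label{cons:levelone}
Let $Q$ be a finite free $W$-module with a nilpotent endomorphism $\cN$. Put
\[\rho(x)=(1+pX)^{\cN/p}x:=\sum_{n\ge0}\ \prod_{i=0}^{n-1}(\cN-ip)\,x\otimes X^{[n]}\ \in\ Q\otimes_WA/uA.\]
The sum converges $p$-adically. The cocycle condition is the formal identity
\[(1+pX_1)^{\cN/p}(1+pX_2)^{\cN/p}=\big(1+p(X_1+X_2+pX_1X_2)\big)^{\cN/p}\]
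of Gao--Min--Wang \cite[Lem.~2.12]{GMW}. Thus $Q$ is a crystal killed by $u$, with $\nabla=\cN$. By Lemma \ref{lem:criterion}(2), this is the only crystal structure on $Q$ with $\nabla=\cN$.
\end{construction}

\subsection{Frobenius pull-backs}

\begin{construction}
Let $N$ be a crystal. Then $\varphi^*N=\gs\otimes_{\varphi,\gs}N$ is a crystal, with
\[\rho(g\otimes x)=\sum_n(1\otimes d_nx)\otimes g(v)\varphi(b_n).\]
Each element of $\varphi^*N$ is uniquely a sum $\sum_{i=0}^{p-1}u^i\otimes x_i$. By Lemma \ref{lem:ring}(3), $\nabla(v^i\varphi(b_n))$ is divisible by $E$. We can therefore define an additive map $\theta:\varphi^*N\to\varphi^*N$ by
\[\theta(u^i\otimes x)=\sum_n\frac{\nabla(v^i\varphi(b_n))}{E}\otimes d_nx,\qquad0\le i<p.\]
It is functorial in $N$, and $E\theta=\nabla$.
\end{construction}

\begin{lemma}\label{lem:theta}
Let $N$ be a crystal.
\begin{enumerate}
\item The map $\theta$ preserves $u\varphi^*N$, and it induces $1\otimes\nabla$ on $\varphi^*N/u=W\otimes_{\varphi}N/u$.
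\item Suppose $N$ is free over $\gs/u^a$, and let $b\le pa$. Then $\theta$ preserves $u^b\varphi^*N$, and $\theta\bmod u^b$ depends only on the crystal $\varphi^*N/u^b$. Moreover
\[\theta(uz)\equiv u(z+\theta z)\pmod{u^2}.\]
\item Suppose $N$ has no $E$-torsion. Then each $E^{-t}\varphi^*N$ is a crystal, and for $z\in\varphi^*N$ we have
\begin{equation}\label{eq:twist}
\nabla_t(E^{-t}z)=E^{1-t}\theta z.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v^i=u^i(1+EX)^i$. Modulo $u$, the element $E^{-1}\nabla((1+EX)^i\varphi(b_n))$ is $p^{-1}$ times the coefficient of $X$ in $(1+pX)^i\varphi(X)^{[n]}$. This equals $i$ for $n=0$, equals $1$ for $n=1$, and vanishes for $n\ge2$. Hence
\begin{equation}\label{eq:leading}
\theta(u^i\otimes x)\equiv u^i\otimes(ix+\nabla x)\pmod{u^{i+1}\varphi^*N},\qquad 0\le i<p.
\end{equation}
By functoriality, $\theta(1\otimes uN)\subset u^p\varphi^*N$. This proves (1).

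In (2), $E$ is a nonzerodivisor on the crystal $\varphi^*N/u^b$. So the first two claims follow from $E\theta=\nabla$. The last one then follows from \eqref{eq:leading} for $i=0,1$.

In (3), the crystal structure is $\rho(E^{-t}z)=E^{-t}\rho(z)\omega^{-t}$. Thus $\nabla_t(E^{-t}z)=E^{-t}\nabla z$.
\end{proof}

\section{Modifications along the Hodge--Tate divisor}\label{sec:modif}

Fix $r\ge1$ from now on. We introduce a class of transversality equations, show that they can always be solved (Proposition \ref{prop:solve}), and attach a new crystal to each solution (Proposition \ref{prop:step}).

\subsection{Strings and jumps}

\begin{defn}\label{def:pattern}
A \emph{pattern} is a finite set $I$ with weights $t_i\in\{0,\dots,r\}$, partitioned into pieces of three kinds.
\begin{enumerate}
\item Single indices of weight $0$.
\item \emph{Strings}: sequences $i_0,\dots,i_{s-1}$ of weights $s,s-1,\dots,1$, where $s\ge1$. We call $i_0$ the \emph{head}.
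\item \emph{Jumps}: single indices $j$ with $t_j\ge2$, each given with an integer $h(j)\ge1$ and two indices $l(j),w(j)$. Here $l(j)$ has weight $t_j-2$, and it is a head if this weight is positive. The index $w(j)$ is a head of weight $\ge t_j-1$.
\end{enumerate}
We require the $w(j)$ to be distinct from each other and from all the $l(j')$.

Consider a $\gs$-module with an additive operator $\theta$. A \emph{solution} of the pattern in this module is a family $(z_i)_{i\in I}$ such that
\begin{align}
\theta z_{i_n}&=z_{i_{n+1}}&&\text{for each string and }0\le n\le s-2,\label{eq:string}\\
\theta z_j&=E^{h(j)}z_{l(j)}+uz_{w(j)}&&\text{for each jump }j.\label{eq:jump}
\end{align}
Thus there is exactly one equation for each index of weight $\ge2$.
\end{defn}

\begin{notation}\label{nota:setup}
In the rest of this section we are given the following data.
\begin{itemize}
\item A torsion $F$-crystal $M$ of height $\le r$, possibly zero. We view $\varphi^*M$ inside $M$ through $\varphi_M$.
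\item A finite free $\gs$-module $P$, with a surjection $f:P\to M$.
\item An integer $a\ge1$ and a crystal structure $\rho$ on $P/u^a$. We assume that $f:P/u^a\to M/u^a$ is horizontal and that $\nabla$ is nilpotent on $P/u$. This gives an operator $\theta$ on $\varphi^*(P/u^a)=\varphi^*P/u^{pa}$.
\item A pattern $I$, and a solution $(\zeta_i)$ in $\varphi^*M$ such that $m_i:=E^{-t_i}\zeta_i$ lies in $M$ for all $i$.
\item A basis $(\bar z_i)$ of $\varphi^*P/u$ which is a solution, and which satisfies $\varphi^*f(\bar z_i)=\zeta_i$ in $\varphi^*M/u$.
\end{itemize}
A \emph{frame} is a family $z=(z_i)$ in $\varphi^*P$ which lifts $(\bar z_i)$ and satisfies $\varphi^*f(z_i)=\zeta_i$. Every frame is a basis of $\varphi^*P$. A frame is \emph{adapted to $\rho$} if its image in $\varphi^*P/u^{pa}$ is a solution.
\end{notation}

\begin{prop}\label{prop:solve}
\leavevmode
\begin{enumerate}
\item Let $1\le b<pa$. Suppose that a frame $z$ satisfies the equations \eqref{eq:string} modulo $u^b$ and the equations \eqref{eq:jump} modulo $u^{b+1}$. Then there is an adapted frame congruent to $z$ modulo $u^b$.
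\item Adapted frames exist.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cK=\ker(\varphi^*f:\varphi^*P\to\varphi^*M)$. Since $\varphi^*M$ has no $u$-torsion, $\cK\cap u^c\varphi^*P=u^c\cK$ for all $c$. Since $f$ is surjective, the image of $\cK$ in $\varphi^*P/u^{pa}$ is the kernel of the map to $\varphi^*M/u^{pa}$. This map commutes with $\theta$, and $(\zeta_i)$ is a solution. We obtain the following principle:
\begin{quote}
if a frame satisfies one of the equations modulo $u^c$, where $c\le pa$, then the difference of the two sides is represented by an element of $u^c\cK$.
\end{quote}

(1) For each jump $j$, represent $\theta z_j-E^{h(j)}z_{l(j)}-uz_{w(j)}$ by $u^{b+1}\kappa$ with $\kappa\in\cK$. Replace $z_{w(j)}$ by $z_{w(j)}+u^b\kappa$. This solves the equation for $j$ and does not affect the other jumps. The string equations still hold modulo $u^b$.

Now go down each string from its head. Represent $\theta z_{i_n}-z_{i_{n+1}}$ by an element of $u^b\cK$, and add this element to $z_{i_{n+1}}$. The indices changed in this way do not occur in \eqref{eq:jump}. So we end with an adapted frame.

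(2) Frames exist, because $\varphi^*f$ is surjective. Any frame $z$ satisfies all the equations modulo $u$. For a jump $j$, represent $\theta z_j-E^{h(j)}z_{l(j)}-uz_{w(j)}$ by $u\kappa$ with $\kappa\in\cK$. The operator $\theta$ is nilpotent on the stable submodule $\cK/u\cK$ of $\varphi^*P/u$. So there is $\kappa'\in\cK$ with $(1+\theta)\kappa'\equiv\kappa\pmod u$. Replace $z_j$ by $z_j-u\kappa'$. By Lemma \ref{lem:theta}(2), the equation for $j$ now holds modulo $u^2$. No other equation involves $z_j$. Having done this for all jumps, apply (1) with $b=1$.
\end{proof}

\subsection{The modified crystal}

\begin{construction}\label{cons:modif}
Let $P^+$ be the free $\gs$-module with basis $(x_i)_{i\in I}$. Define $f^+:P^+\to M$ by $f^+(x_i)=m_i$. For a frame $z$, define
\[F_z:\varphi^*P\to P^+,\qquad F_z(z_i)=E^{t_i}x_i.\]
The map $F_z$ is injective, also modulo every power of $u$. Its cokernel is killed by $E^r$, and
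\begin{equation}\label{eq:compat}
f^+\circ F_z=\varphi_M\circ\varphi^*f.
\end{equation}
\end{construction}

\begin{prop}\label{prop:step}
Let $z$ be a frame adapted to $\rho$.
\begin{enumerate}
\item There is a unique crystal structure $\rho^+$ on $P^+/u^{pa}$ for which $F_z$ is horizontal modulo $u^{pa}$.
\item The map $f^+:P^+/u^{pa}\to M/u^{pa}$ is horizontal.
\item For $b\le pa$, the structure $\rho^+\bmod u^b$ depends only on $z\bmod u^b$ and on the crystal $\varphi^*P/u^b$.
\end{enumerate}
\end{prop}

\begin{proof}
The element $E$ is a nonzerodivisor on $(P^+/u^b)\otimes_\gs A$, and $F_z$ is bijective after inverting $E$. This gives the uniqueness in (1), and also (3).

Use $F_z$ to identify $P^+/u^{pa}$ with the submodule of the crystal $E^{-r}\varphi^*(P/u^a)$ generated by the $x_i=E^{-t_i}z_i$. By \eqref{eq:twist}, we have
\begin{align*}
\nabla_{t_i}x_i&=E^{1-t_i}F_z(\theta z_i)&&\text{if }t_i\le1,\\
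\nabla_{t_{i_n}}x_{i_n}&=x_{i_{n+1}}&&\text{in a string, if }t_{i_n}\ge2,\\
\nabla_{t_j}x_j&=E^{h(j)-1}x_{l(j)}+uE^{t_{w(j)}+1-t_j}x_{w(j)}&&\text{for a jump }j.
\end{align*}
All the exponents of $E$ are nonnegative. So Lemma \ref{lem:criterion}(1) proves (1).

Since $(\zeta_i)$ is a solution, the last two formulas hold in $M$ with $m_i$ in place of $x_i$. If $t_i\le1$, then \eqref{eq:compat}, the functoriality of $\theta$ and \eqref{eq:twist} give
\[f^+(\nabla_{t_i}x_i)=E^{1-t_i}\theta\zeta_i=\nabla_{t_i}m_i\quad\text{in }M/u^{pa}.\]
Thus (2) follows from Lemma \ref{lem:criterion}(2).
\end{proof}

\section{A fixed point over the log point}\label{sec:logpoint}

Let $M\neq0$ be a torsion $F$-crystal of height $\le r$. This section studies the reduction modulo $u$ of Construction \ref{cons:modif}. The main result is Proposition \ref{prop:fixed}, which produces a fixed point of finite rank that surjects onto $M/uM$. Only linear algebra over $W$ is involved.

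\subsection{Monodromy on $M/uM$}

\begin{notation}
Put $\bM=M/uM$, and let $\lambda$ be its length. Write $\bar m$ for the image of $m\in M$ in $\bM$. For a $W$-module $Q$, put $Q^\varphi=W\otimes_{\varphi,W}Q$, so that $\varphi^*M/u=\bM^\varphi$. There are three operators on $\bM$:
\begin{itemize}
\item the linear operator $\cN$ induced by $\nabla$;
\item the $\varphi$-linear operator $\Phi$ induced by $m\mapsto\varphi_M(1\otimes m)$;
\item the $\varphi^{-1}$-linear operator $\cV$, for which $E^rm\in\varphi^*M$ has image $1\otimes\cV\bar m$ in $\bM^\varphi$.
\end{itemize}
Since $\nabla=E\theta$ on $\varphi^*M$, we have $\cN\Phi=p\Phi\cN$. By Fitting's lemma, $\bM=\bM'\oplus\bM''$, where $\cV$ is bijective on $\bM'$ and nilpotent on $\bM''$.
\end{notation}

\begin{lemma}\label{lem:griffiths}
\leavevmode
\begin{enumerate}
\item Let $m\in M$ and $0\le n\le r$. The element $\theta^n(E^rm)\in\varphi^*M$ has image $1\otimes\cN^n\cV\bar m$ in $\bM^\varphi$. It lies in $E^{r-n}M$, and $E^{n-r}\theta^n(E^rm)$ has image $\cN^n\bar m$ in $\bM$.
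\item We have $\cN^{r+1}\bM=0$ and $\cN^r\bM''=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (1) is Lemma \ref{lem:theta}(1). By \eqref{eq:twist} and induction on $n$,
\[E^{n-r}\theta^n(E^rm)=\nabla_{r-n+1}\cdots\nabla_{r-1}\nabla_r\,m,\]
which gives the other claims.

Taking $n=r$ in (1) gives $\cN^r=\Phi\cN^r\cV$, and hence $\cN^{r+1}=p\Phi\cN^{r+1}\cV$. Iterating these two identities proves (2).
\end{proof}

\subsection{Objects and moves}

\begin{defn}
An \emph{object} is a finite free $W$-module $Q$ with a nilpotent endomorphism $\cN$ and a linear map $\bar f:Q\to\bM$ commuting with $\cN$. We put $\theta=1\otimes\cN$ on $Q^\varphi$, and we let $u$ act as zero.

A \emph{move} $Q\mv Q^+$ between two objects consists of the following.
\begin{enumerate}
\item A pattern $I$, and a solution $(\zeta_i)$ in $\varphi^*M$ with $m_i:=E^{-t_i}\zeta_i\in M$.
\item A basis $(\bar z_i)$ of $Q^\varphi$ which is a solution, and such that $(1\otimes\bar f)(\bar z_i)$ is the image of $\zeta_i$ in $\bM^\varphi$.
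\item An identification of $Q^+$ with the lattice in $Q^\varphi[1/p]$ spanned by the $\bar x_i:=p^{-t_i}\bar z_i$. Under it, the endomorphism $\cN$ of $Q^+$ must be $p\theta$, and the map $Q^+\to\bM$ must send $\bar x_i$ to $\bar m_i$.
\end{enumerate}
A direct sum of moves is a move. A move is \emph{idle} if all weights are $0$. For an idle move, any basis $(\bar z_i)$ and any lifts $\zeta_i$ may be used.
\end{defn}

\begin{construction}[The objects]\label{cons:objects}
Put $c=\max(\lambda,2)$. Choose $\mu_1,\dots,\mu_c\in M$ whose images lie in $\bM''$ and generate it. Choose $\mu'_1,\dots,\mu'_{c'}\in M$ whose images form a minimal generating set of $\bM'$.
\begin{enumerate}
\item The object $H$ is the free $W[\cN]/(\cN^{r+1})$-module on generators $g_1,\dots,g_{c'}$, with $\bar f(g_\alpha)=\bar\mu'_\alpha$.
\item Let $\mathbf h=(h_{\alpha,n})$ be a family of integers $\ge0$, indexed by $1\le\alpha\le c$ and $1\le n\le r-1$. The object $B(\mathbf h)$ has basis $e_{\alpha,n}$, for $1\le\alpha\le c$ and $0\le n\le r-1$, with
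\[\cN e_{\alpha,n}=p^{h_{\alpha,n}}e_{\alpha,n-1}\ \ (n\ge1),\qquad\cN e_{\alpha,0}=0,\qquad\bar f=0.\]
We write $B(j)$ if all $h_{\alpha,n}$ equal $j$.
\item For $j\ge0$, the object $L_j$ has the same module and the same $\cN$ as $B(j)$, but
\[\bar f(e_{\alpha,n})=\Phi^j\cN^{r-1-n}\bar\mu_\alpha.\]
\item Let $U=W^\lambda$, and choose a surjection $\tau:U\to\Phi^\lambda\bM$. The object $O$ is a sum $\bigoplus_{n=0}^rUo_n$ of $r+1$ copies of $U$, with
\[\cN(xo_n)=xo_{n-1}\ \ (n\ge2),\qquad\cN(xo_1)=p^\lambda xo_0,\qquad\cN(xo_0)=0.\]
The map $\bar f$ is $\tau$ on $Uo_0$ and is zero on the other copies.
\end{enumerate}
In each case $\bar f$ commutes with $\cN$. This follows from Lemma \ref{lem:griffiths}(2), from $\cN\Phi^j=p^j\Phi^j\cN$, and from $p^\lambda\bM=0$. Note that $\bar f$ is surjective on $H\oplus L_0$, and that there are idle moves
\[L_j\mv L_{j+1},\qquad B(j)\mv B(j+1).\]
\end{construction}

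\begin{lemma}\label{lem:moves}
There are moves without jumps
\[H\mv H,\qquad O\mv O,\qquad L_0\oplus B(0)\mv L_1\oplus L_0.\]
\end{lemma}

\begin{proof}
\emph{The first move.} The elements $\cV\bar\mu'_\alpha$ form another minimal generating set of $\bM'$. So $\bigoplus_\alpha Wg_\alpha$ has a basis $(q_\alpha)$ with $\bar f(q_\alpha)=\cV\bar\mu'_\alpha$. For $0\le n\le r$ put
\[\bar z_{\alpha,n}=1\otimes\cN^nq_\alpha,\qquad t_{\alpha,n}=r-n,\qquad\zeta_{\alpha,n}=\theta^n(E^r\mu'_\alpha).\]
For each $\alpha$, the indices with $n<r$ form a string. The operator $p\theta$ sends $\bar x_{\alpha,n}$ to $\bar x_{\alpha,n+1}$ for $n<r$, and it kills $\bar x_{\alpha,r}$. By Lemma \ref{lem:griffiths}(1), these data satisfy the conditions on a move, and $\bar m_{\alpha,n}=\cN^n\bar\mu'_\alpha$. So the target is $H$.

\emph{The second move.} Use a basis of $U$ in each copy, and give the copy $Uo_n$ weight $n$. The indices of positive weight form strings, and for them we take $\zeta_i=0$. For the others we take arbitrary lifts. The target is $O$, except that $\tau$ is replaced by the linear map which agrees with $\Phi\circ\tau$ on the basis. That map is again a surjection onto $\Phi^{\lambda+1}\bM=\Phi^\lambda\bM$. Since $W$ is local, two surjections from $U$ onto the same module differ by an automorphism of $U$. So the target is isomorphic to $O$.

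\emph{The third move.} Choose $q_\alpha\in L_0$ with $\bar f(q_\alpha)=\cV\bar\mu_\alpha\in\bM''$. Let $e_\alpha$ be the basis vector $e_{\alpha,r-1}$ of $B(0)$. For $0\le n<r$ put
\[\bar z_{\alpha,n}=1\otimes\cN^n(q_\alpha+e_\alpha),\qquad t_{\alpha,n}=r-n,\qquad\zeta_{\alpha,n}=\theta^n(E^r\mu_\alpha).\]
These are strings, and the $\bar z_{\alpha,n}$ project to a basis of $B(0)^\varphi$. Complete them with the data of the idle move $L_0\mv L_1$. We have $\cN^r(q_\alpha+e_\alpha)=0$. So, as in the first case, the $\bar x_{\alpha,n}$ span a copy of $L_0$ complementary to $L_1$.
\end{proof}

The next lemma shows that after enough idle moves, a block no longer sees $\bM$.

\begin{lemma}\label{lem:absorb}
The objects $L_\lambda\oplus O$ and $B(\lambda)\oplus O$ are isomorphic.
\end{lemma}

\begin{proof}
We have $\bar f(L_\lambda)\subset\Phi^\lambda\bM$. Choose $y_{\alpha,n}\in U$ with $\tau(y_{\alpha,n})=\bar f(e_{\alpha,n})$. Define $g:L_\lambda\to O$ by
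\[g(e_{\alpha,n})=y_{\alpha,n}o_0+\sum_{i=1}^np^{\lambda(i-1)}y_{\alpha,n-i}\,o_i.\]
Then $\cN g(e_{\alpha,n})=p^\lambda g(e_{\alpha,n-1})$ for $n\ge1$, and $\cN g(e_{\alpha,0})=0$. So $g$ commutes with $\cN$. Also $\bar f\circ g=\bar f$. Hence the elements $e_{\alpha,n}-g(e_{\alpha,n})$ span a complement to $O$ which is isomorphic to $B(\lambda)$.
\end{proof}

\subsection{Restoring the monodromy}
The following lemma is the only place where jumps are needed.

\begin{lemma}\label{lem:restore}
For every $\mathbf h$ there is a finite sequence of moves
\[B(\mathbf h)=B(\mathbf h^0)\mv B(\mathbf h^1)\mv\cdots\mv B(0)\]
in which all $\zeta_i$ are zero. Its length can be chosen to depend only on $r$, $c$ and $\mathbf h$.
\end{lemma}

\begin{proof}
For $1\le\gamma\le c$, let $s_\gamma$ be the smallest $n\ge1$ with $h_{\gamma,n}>0$. Put $s_\gamma=r$ if there is no such $n$. If all $s_\gamma$ equal $r$, there is nothing to do.

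Otherwise choose $\alpha$ such that $s:=s_\alpha$ is minimal, so that $s\le r-1$. Choose $\beta\neq\alpha$, which is possible as $c\ge2$. Take the basis $\bar z_{\gamma,n}=1\otimes e_{\gamma,n}$, with weights
\[
t_{\gamma,n}=\begin{cases}n+1&n<s_\gamma\\0&n\ge s_\gamma\end{cases}\quad(\gamma\ne\alpha),
\qquad\qquad
t_{\alpha,n}=\begin{cases}n&n<s\\s+1&n=s\\0&n>s.\end{cases}
\]
All these weights are at most $r$. For $\gamma\ne\alpha$, the indices $(\gamma,s_\gamma-1),\dots,(\gamma,0)$ form a string. If $s\ge2$, so do $(\alpha,s-1),\dots,(\alpha,1)$. We declare $j=(\alpha,s)$ to be a jump, with
\[h(j)=h_{\alpha,s},\qquad l(j)=(\alpha,s-1),\qquad w(j)=(\beta,s_\beta-1).\]
Here $t_{l(j)}=s-1=t_j-2$ and $t_{w(j)}=s_\beta\ge s=t_j-1$. So this is a pattern. The $\bar z_{\gamma,n}$ form a solution, since $u$ acts as $0$ and $E$ acts as $p$.

The target of this move is $B(\mathbf h')$, where
\[h'_{\gamma,n}=h_{\gamma,n}+1-t_{\gamma,n}+t_{\gamma,n-1}.\]
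Thus $h'_{\gamma,n}=0$ whenever $n<s_\gamma$, and $h'_{\alpha,s}=h_{\alpha,s}-1$. All the remaining entries increase.

Repeat the move with the same $\alpha$. After $h_{\alpha,s}$ moves, $s_\alpha$ has increased and the other $s_\gamma$ are unchanged. Since $\sum_\gamma s_\gamma\le cr$, the process ends at $B(0)$. The recursion for $\mathbf h$ involves only $r$ and $c$.
\end{proof}

\subsection{Closing the cycle}

\begin{construction}\label{cons:Q}
Put $B_0=B(\lambda)$ and $B_1=B(\lambda+1)$. Start with the idle move $B_0\mv B_1$, taking all $\zeta_i=0$. By Lemma \ref{lem:restore}, continue it to a sequence
\[B_0\mv B_1\mv\cdots\mv B_\ell=B(0),\qquad\ell\ge1.\]
Define
\[Q=H\oplus O\oplus\bigoplus_{j=0}^{\lambda-1}L_j\oplus\bigoplus_{\nu=0}^{\ell}B_\nu.\]
\end{construction}

\begin{prop}\label{prop:fixed}
The map $\bar f:Q\to\bM$ is surjective, and the rank of $Q$ is bounded in terms of $r$ and $\lambda$. There is a move $Q\mv Q$.
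\end{prop}

\begin{proof}
The object $Q$ contains $H\oplus L_0$, so $\bar f$ is surjective. Its rank is $(r+1)(c'+\lambda)+cr(\lambda+\ell+1)$. Here $c'\le\lambda$, and $c$ and $\ell$ depend only on $r$ and $\lambda$.

Take the direct sum of the moves
\begin{gather*}
H\mv H,\qquad O\mv O,\qquad L_0\oplus B_\ell\mv L_1\oplus L_0,\\
L_j\mv L_{j+1}\quad(1\le j<\lambda),\qquad B_{\nu-1}\mv B_\nu\quad(1\le\nu\le\ell).
\end{gather*}
Its source is $Q$, and its target is
\[H\oplus O\oplus\bigoplus_{j=0}^{\lambda}L_j\oplus\bigoplus_{\nu=1}^{\ell}B_\nu.\]
Identify this target with $Q$, using Lemma \ref{lem:absorb} on $L_\lambda\oplus O$ and the identity on the other summands.
\end{proof}

\section{Torsion $F$-crystals as quotients of free $F$-crystals}\label{sec:lift}

We now lift the fixed point of Proposition \ref{prop:fixed} to $\gs$, and prove Theorem \ref{thm:main}.

\begin{notation}\label{nota:lift}
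Keep the notations of \S\ref{sec:logpoint}. Let $I$, $t_i$, $\zeta_i$, $m_i$, $\bar z_i$, $\bar x_i$ be the data of the move $Q\mv Q$ just constructed. Put
\[P=\bigoplus_{i\in I}\gs x_i,\qquad f:P\to M,\quad f(x_i)=m_i.\]
Identify $P/u$ with $Q$ by $x_i\mapsto\bar x_i$. Then $f$ lifts $\bar f$, so $f$ is surjective.

A \emph{structure of level $a$} is a crystal structure on $P/u^a$ such that $\nabla$ induces $\cN$ on $Q$ and $f$ is horizontal modulo $u^a$. By Construction \ref{cons:levelone} and Lemma \ref{lem:criterion}(2), there is exactly one structure $\rho_0$ of level $1$.

A structure $\rho$ of level $a$ places us in the situation of Notation \ref{nota:setup}, with $P^+=P$ and $f^+=f$. If $z$ is a frame adapted to $\rho$, let $S(\rho,z)$ be the crystal structure given by Proposition \ref{prop:step}. Modulo $u$, its operator $\nabla$ is $p\theta$, which equals $\cN$ by the definition of a move. So $S(\rho,z)$ is a structure of level $pa$.
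\end{notation}

The first step of the iteration needs extra care when $p=2$.

\begin{lemma}\label{lem:start}
There are a frame $z^0$ adapted to $\rho_0$, and a frame $z^1$ adapted to $\rho_1:=S(\rho_0,z^0)$, such that $z^1\equiv z^0\pmod{u^2}$.
\end{lemma}

\begin{proof}
Take any frame $z^0$ adapted to $\rho_0$. Since $\rho_1\equiv\rho_0\pmod u$, it satisfies all the equations for $\rho_1$ modulo $u^p$. If $p\ge3$, we conclude by Proposition \ref{prop:solve}(1) with $b=2$.

Let $p=2$. The same proposition applies once $z^0$ satisfies the jump equations for $\rho_1$ modulo $u^3$. We arrange this by changing some components of $z^0$.

For $1\le\nu\le\ell$, let $I_\nu\subset I$ be the pattern of the move $B_{\nu-1}\mv B_\nu$, and put $P_\nu=\bigoplus_{i\in I_\nu}\gs x_i$. Then $P_\nu/u=B_\nu$ and $f(P_\nu)=0$. All jumps lie in $I_2\cup\dots\cup I_\ell$, and no equation links $I_\nu$ to its complement.

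Note that $\varphi^*B_{\nu-1}$ is a direct summand of the crystal $\varphi^*Q=\varphi^*P/u^2$. Suppose that $(z^0_i)_{i\in I_\nu}$ reduces modulo $u^2$ to a solution in this summand. Proposition \ref{prop:step}, applied to a lift of $B_{\nu-1}$ with $M=0$, then gives a crystal structure on $P_\nu/u^2$. By the uniqueness in that proposition, it makes $P_\nu/u^2$ a subcrystal of $(P/u^2,\rho_1)$, whatever the other components of the adapted frame $z^0$ are.

We choose these components by induction on $\nu$. The pattern $I_1$ has no equations. For $i\in I_1$, lift $\bar z_i$ first to $\varphi^*B_0$, and then to $\ker\varphi^*f$. The second lift exists because $\varphi^*B_0$ maps to zero in $\varphi^*M/u^2$.

For $\nu\ge2$, the crystal $P_{\nu-1}/u^2$ is already determined. Apply Proposition \ref{prop:solve}(2) to it, with $M=0$ and $a=2$. We get elements $(z^0_i)_{i\in I_\nu}$ of $\varphi^*P_{\nu-1}$ which lift the $\bar z_i$ and solve $I_\nu$ modulo $u^4$. Modulo $u^2$ they form a solution in $\varphi^*B_{\nu-1}$, so the induction continues.

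The resulting frame $z^0$ is adapted to $\rho_0$, and it satisfies the jump equations for $\rho_1$ modulo $u^4$.
\end{proof}

\begin{prop}\label{prop:limit}
There are a crystal structure on $P$ and a frame $z$ such that $F_z:\varphi^*P\to P$ and $f:P\to M$ are horizontal.
\end{prop}

\begin{proof}
Put $a_0=1$, $a_1=2$, and $a_{n+1}=pa_n-1$ for $n\ge1$. Then $a_n\le p^n$ and $a_{n+1}\le pa_n$ for all $n$, and $a_n\to\infty$.

We construct structures $\rho_n$ of level $p^n$ and frames $z^n$ adapted to $\rho_n$, with $\rho_{n+1}=S(\rho_n,z^n)$, such that
\begin{equation}\label{eq:cauchy}
z^n\equiv z^{n-1}\pmod{u^{a_n}}\quad(n\ge1),\qquad\qquad\rho_{n+1}\equiv\rho_n\pmod{u^{a_n}}\quad(n\ge0).
\end{equation}

Lemma \ref{lem:start} gives $z^0$ and $z^1$, and we have $\rho_1\equiv\rho_0\pmod u$. Let $n\ge1$. Suppose that $z^0,\dots,z^n$ have been constructed, that $z^n\equiv z^{n-1}\pmod{u^{a_n}}$, and that $\rho_n\equiv\rho_{n-1}\pmod{u^{a_{n-1}}}$.

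The structures $\rho_n$ and $\rho_{n-1}$ define the same crystal $\varphi^*P/u^{pa_{n-1}}$. As $a_n\le pa_{n-1}$, Proposition \ref{prop:step}(3) gives $\rho_{n+1}\equiv\rho_n\pmod{u^{a_n}}$. The operators $\theta$ attached to $\rho_{n+1}$ and $\rho_n$ therefore agree modulo $u^{pa_n}$. So $z^n$ satisfies all the equations for $\rho_{n+1}$ modulo $u^{pa_n}=u^{a_{n+1}+1}$. Proposition \ref{prop:solve}(1) now gives a frame $z^{n+1}$ adapted to $\rho_{n+1}$ with $z^{n+1}\equiv z^n\pmod{u^{a_{n+1}}}$. This completes the induction.

The rings $\gs$ and $A$ are $u$-adically complete. By \eqref{eq:cauchy}, the $z^n$ converge to a frame $z$, and the $\rho_n$ converge to a map $\rho:P\to P\otimes_\gs A$. The axioms of a crystal, and the horizontality of $F_z$ and $f$, hold modulo $u^{a_n}$ for every $n$. They are identities in the $u$-adically separated modules $P\otimes_\gs\gs^j$ ($j\le2$) and $M\otimes_\gs A$. Hence they hold exactly.
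\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) We may assume $M\ne0$. By Proposition \ref{prop:limit}, $(P,F_z)$ is a free $F$-crystal of height $\le r$. By \eqref{eq:compat}, $f$ is a surjection of $F$-crystals. The rank of $P$ is that of $Q$, which is bounded in terms of $r$ and $\lambda$, and $\lambda$ is the length of $T(M)$.

Let $P'=\ker f$. It is a subcrystal, and $F_z(\varphi^*P')\subset P'$. The module $M$ has depth $1$ over the two-dimensional regular local ring $\gs$, so $P'$ is free by the Auslander--Buchsbaum formula. Since $\varphi_M$ is injective, the snake lemma embeds $P'/F_z(\varphi^*P')$ into $P/F_z(\varphi^*P)$. So $P'$ has height $\le r$.

(2) If $M$ is a torsion $F$-crystal of height $\le r$, then $T(M)=T(P)/T(P')$ by (1). By Theorem \ref{thm:DL}, $T(P)$ is a semi-stable lattice with weights in $[0,r]$.

Conversely, let $L'\subset L$ be semi-stable lattices with weights in $[0,r]$, with $p^nL\subset L'$. By Theorem \ref{thm:DL}, the inclusion comes from a map $\iota:P'\to P$ of free $F$-crystals of height $\le r$. The map $p^n:L\to L'$ gives a map $P\to P'$ whose two composites with $\iota$ are $p^n$. So $\iota$ is injective, and its cokernel $M$ is killed by $p^n$. As $M$ has projective dimension $\le1$, it has no $u$-torsion. The induced map $\varphi^*M\to M$ has cokernel killed by $E^r$. It is bijective after inverting $E$, hence injective. Thus $M$ is a torsion $F$-crystal of height $\le r$, and $T(M)=L/L'$.
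\end{proof}

\section{Torsion \'etale cohomology: semi-stable case}\label{sec:geo}

It remains to prove Theorem \ref{thm:geo}. Let $\fx$ be a proper semi-stable formal scheme over $\ok$. Thus $\fx$ is, \'etale locally, \'etale over
\[\mathrm{Spf}\ \ok\langle T_0,\dots,T_s,T_{s+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_0\cdots T_s-\pi).\]
With its canonical log structure, $\fx$ is log smooth over $\ok$, and its reduction modulo $p$ is of Cartier type. For a log prism $(B,J)$ over $\ok$, write $\mathcal C(B)$ for the log prismatic cohomology of $\fx_{B/J}$ relative to $B$. Quotients of complexes are derived.

\begin{theorem}[Koshikawa \cite{Kos}, Koshikawa--Yao \cite{KY}]\label{thm:KY}
\leavevmode
\begin{enumerate}
\item The complex $\mathcal C(\gs)$ is perfect. The formation of $\mathcal C(B)$ and of its Frobenius is functorial in $B$, and commutes with derived base change.
\item We have $\mathcal C(\gs)=\rg(\fx_\et,\cD)$ for a complex $\cD$ of sheaves of $\gs$-modules. The sheaf $\mathcal H^j(\cD/E)$ is isomorphic to the locally free sheaf $\Omega^j_{\fx,\log}$ of log differentials over $\ok$.
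\item Frobenius induces an isomorphism $\varphi^*\cD\simeq L\eta_E\cD$.
\item There is a functorial, hence $G_K$-equivariant, isomorphism
\[\rg_\et(\fx_C,\bZ/p^n)\simeq\big((\mathcal C(\ainf)/p^n)[1/E]\big)^{\varphi=1}.\]
\end{enumerate}
\end{theorem}

The next proposition is the log version of a known consequence of these results, cf.\ \cite[\S15]{BS} and \cite[\S7]{LL} for smooth $\fx$.

\begin{prop}\label{prop:coh}
For $i,n\ge1$ there is a torsion $F$-crystal $M$ of height $\le i$ with $T(M)\cong H^i_\et(\fx_C,\bZ/p^n)$.
\end{prop}

\begin{proof}
Let $M_0=H^i(\mathcal C(\gs)/p^n)$. The Frobenius of $\gs$ is flat, and so are the structure maps from $\gs$ to $\gs^1$, $\gs^2$ and $\ainf$. By Theorem \ref{thm:KY}(1), $M_0$ is therefore a crystal with a horizontal map $\varphi^*M_0\to M_0$, and
\[M_0\otimes_\gs\ainf=H^i(\mathcal C(\ainf)/p^n)\]
compatibly with $\varphi$ and $G_K$.

The submodule $M_0[u^\infty]$ is a subcrystal, because $v/u$ is a unit. It is also stable under Frobenius. Put $M=M_0/M_0[u^\infty]$, with the induced map $\varphi_M$.

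We now bound the height. Put $\cD_n=\cD/p^n$. A representative of $\cD$ with $\gs$-flat terms gives a natural map
\[(L\eta_E\cD)/p^n\to L\eta_E\cD_n,\]
which is an isomorphism after inverting $E$. By \cite[Prop.~6.12]{BMS}, its reduction modulo $E$ is the map of Bockstein complexes
\[\mathcal H^\bullet(\cD/E)/p^n\to\mathcal H^\bullet(\cD_n/E).\]
This is an isomorphism, since the sheaves $\Omega^j_{\fx,\log}$ have no $p$-torsion. With Theorem \ref{thm:KY}(3), we get $\varphi^*\cD_n\simeq L\eta_E\cD_n$.

By \cite[Lem.~6.9]{BMS}, there is a map $E^i\gs\otimes_\gs\tau^{\le i}\cD_n\to L\eta_E\cD_n$ which becomes the canonical one after inverting $E$. Moreover $H^i(\fx_\et,\tau^{\le i}\cD_n)=M_0$. So, inside $M[1/E]=M_0[1/E]$, the image of $\varphi_M$ contains $E^iM$.

In particular $\varphi_M[1/u]$ is a surjection between $\gs[1/u]/p^n$-modules of the same finite length, hence a bijection. Since $\varphi^*M$ has no $u$-torsion, $\varphi_M$ is injective. Thus $M$ is a torsion $F$-crystal of height $\le i$.

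Finally, $(\ainf/p^n)[1/E]=W_n(C^\flat)$. The operator $\varphi-1$ is surjective on every \'etale $\varphi$-module over this ring. So Theorem \ref{thm:KY}(4) gives $H^i_\et(\fx_C,\bZ/p^n)\cong(M_0\otimes_\gs W_n(C^\flat))^{\varphi=1}=T(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Part (1) follows from Proposition \ref{prop:coh} and Theorem \ref{thm:main}(2).

For (2), write $H^i_\et(\fx_C,\bZ/p^n)=L_1/L$ with semi-stable lattices $L\subset L_1$ as in (1). Then $p^nL_1\subset L$, and multiplication by $p^n$ embeds $L_1/L$ into $L/p^nL$.

For (3), let $\Lambda=H^i_\et(\fx_C,\bZ_p)$. It is finitely generated, and $\Lambda/\Lambda_{\mathrm{tor}}$ is a semi-stable lattice with weights in $[0,i]$ by the semi-stable comparison theorem \cite[Thm.~9.5]{CK}. Choose $n$ with $p^n\Lambda_{\mathrm{tor}}=0$. Then
\[\Lambda\hookrightarrow\Lambda/\Lambda_{\mathrm{tor}}\oplus\Lambda/p^n\Lambda\hookrightarrow\Lambda/\Lambda_{\mathrm{tor}}\oplus H^i_\et(\fx_C,\bZ/p^n).\]
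By (1), the last term is a quotient of a semi-stable lattice with weights in $[0,i]$. The preimage of $\Lambda$ in that lattice is again such a lattice, and it surjects onto $\Lambda$.
\end{proof}

\begin{thebibliography}{GMW24}

\bibitem[BBM82]{BBM}
P.~Berthelot, L.~Breen, and W.~Messing.
\emph{Th\'eorie de Dieudonn\'e cristalline II}.
Lecture Notes in Math. 930, Springer, 1982.

\bibitem[BMS18]{BMS}
B.~Bhatt, M.~Morrow, and P.~Scholze.
Integral $p$-adic Hodge theory.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 128:219--397, 2018.

\bibitem[BS22]{BS}
B.~Bhatt and P.~Scholze.
Prisms and prismatic cohomology.
\emph{Ann. of Math. (2)}, 196(3):1135--1275, 2022.

\bibitem[CL11]{CL}
X.~Caruso and T.~Liu.
Some bounds for ramification of $p^n$-torsion semi-stable representations.
\emph{J. Algebra}, 325:70--96, 2011.

\bibitem[\v CK19]{CK}
K.~\v Cesnavi\v cius and T.~Koshikawa.
The $A_{\mathrm{inf}}$-cohomology in the semistable case.
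\emph{Compos. Math.}, 155(11):2039--2128, 2019.

\bibitem[\v Cou21]{Cou}
P.~\v Coupek.
Crystalline condition for $A_{\mathrm{inf}}$-cohomology and ramification bounds.
arXiv:2108.03833.

\bibitem[DL26]{DL}
H.~Du and T.~Liu.
A prismatic approach to $(\varphi,\hat G)$-modules and $F$-crystals.
\emph{J. Eur. Math. Soc.}, 2026.

\bibitem[EG15]{EG}
M.~Emerton and T.~Gee.
$p$-adic Hodge-theoretic properties of \'etale cohomology with mod $p$ coefficients, and the cohomology of Shimura varieties.
\emph{Algebra Number Theory}, 9(5):1035--1088, 2015.

\bibitem[FL82]{FL}
J.-M.~Fontaine and G.~Laffaille.
Construction de repr\'esentations $p$-adiques.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 15(4):547--608, 1982.

\bibitem[FM87]{FM}
J.-M.~Fontaine and W.~Messing.
$p$-adic periods and $p$-adic \'etale cohomology.
In \emph{Current trends in arithmetical algebraic geometry}, Contemp. Math. 67, pages 179--207, 1987.

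\bibitem[GMW24]{GMW}
H.~Gao, Y.~Min, and Y.~Wang.
Prismatic crystals and $p$-adic Riemann--Hilbert correspondence.
arXiv:2411.18780.

\bibitem[Kis06]{Kis}
M.~Kisin.
Crystalline representations and $F$-crystals.
In \emph{Algebraic geometry and number theory}, Progr. Math. 253, pages 459--496, Birkh\"auser, 2006.

\bibitem[Kos20]{Kos}
T.~Koshikawa.
Logarithmic prismatic cohomology I.
arXiv:2007.14037.

\bibitem[KY23]{KY}
T.~Koshikawa and Z.~Yao.
Logarithmic prismatic cohomology II.
arXiv:2306.00364.

\bibitem[LL20]{LL}
S.~Li and T.~Liu.
Comparison of prismatic cohomology and derived de Rham cohomology.
arXiv:2012.14064.

\end{thebibliography}

\end{document}
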